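\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,eucal}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\w}{\boldsymbol w}
\newcommand{\ga}{\gamma}
\newcommand{\ot}{\otimes}
\newcommand{\unit}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\VV}{\mathcal V}
\newcommand{\UU}{\mathfrak U}
\newcommand{\fM}{\mathfrak M}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Hom}{Hom}
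\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\gl}{gl}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\hkr}{hkr}

\title{Matrix factorizations and categorical field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We lift the cohomological field theory of Polishchuk and Vaintrob to the level of categories. With a quasihomogeneous isolated singularity and a finite, possibly non-abelian, group of its symmetries we associate a smooth and proper dg-category $\CC$ and functors $\CC^{\ot r}\to D^b(\M_{g,r})$. They satisfy the gluing, unit and metric axioms in all genera, on the Deligne--Mumford stacks themselves and with no correction terms. The category $\CC$ consists of matrix factorizations on spaces of jets with poles. For diagonal groups, passing to Hochschild homology gives the Polishchuk--Vaintrob theory transformed by an explicit $R$-matrix. We also express all the components of that theory through the reduced ones.
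\end{abstract}

\section*{Introduction}

A cohomological field theory (CohFT) on a vector space $\HH$ is a system of maps $\HH^{\ot r}\to H^*(\M_{g,r})$ compatible with gluing curves and forgetting points \cite{KM}. Fan, Jarvis and Ruan \cite{FJR} attached such a theory to a quasihomogeneous isolated singularity $\w$ and a group $G$ of its diagonal symmetries. An algebraic construction was found by Polishchuk and Vaintrob. Their main theorem \cite[Thm.\ 5.1.2]{PV} gives a CohFT $\Lambda^R$ with coefficients in the representation ring $R$ of $G$ on the space
$$\HH(\w,G)=\bigoplus_{\ga\in G}HH_*(\MF_\Gamma(\w_\ga)).$$
Here $\w_\ga$ is the restriction of $\w$ to the fixed locus of $\ga$, and $\MF_\Gamma$ denotes graded equivariant matrix factorizations. The maps $\Lambda^R$ come from functors. However, these functors take values in sheaves on moduli of spin curves, and they factorize only there. For this reason \cite{PV} speaks of a categorification in a weak sense, and leaves open the existence of a K-theoretic version.

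The construction has since been extended to non-abelian groups \cite{P} and to gauged linear sigma models \cite{CFGKS,FK}, and a topological version was given in \cite{KL}. In these works the gluing axiom on $\M_{g,r}$ is again a statement about cohomology classes. In Gromov--Witten theory Mann and Robalo \cite{MR} obtained, in genus zero, a \emph{lax} action on derived categories, in which the gluing morphisms need not be invertible. They suggested that a lax action should also exist on matrix factorizations.

In this paper we construct a theory in which these morphisms are invertible. For any finite group $G$ of symmetries, abelian or not, that commutes with the grading and contains the exponential grading element, we define a smooth and proper dg-category $\CC$, objects $\unit\in\CC$ and $\Delta\in\CC\ot\CC$, and functors
$$\Phi_{g,r}:\CC^{\ot r}\to D^b(\M_{g,r})$$
for which \emph{every axiom of a CohFT with unit holds as an isomorphism of functors} (Theorem \ref{main}). In particular, we get a field theory in K-theory, with integer coefficients and including the broad sectors.

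For diagonal $G$ one has $HH_*(\CC)=\HH(\w,G)$, and the induced CohFT is obtained from $\Lambda^R$ by an explicit invertible transformation (Theorem \ref{comparison}). Thus the theory of \cite{PV} is recovered from ours. We also show that the component of $\Lambda^R$ at $h\in G$ is the reduced theory of $\w_h$ twisted by a characteristic class (Theorem \ref{components}).

The obstacle to factorization on $\M_{g,r}$ is that the moduli of spin curves are ramified over the boundary. The preimage of a boundary divisor is a thickening $t^m=0$, along which the fundamental matrix factorization is not constant. We absorb this thickening into the state category. To do so we allow the fields to have poles of order less than $1$ at the marked points, and use the residue of $\w$ as a potential on their jets. The resulting category is glued from the summands of the categories $\MF_\Gamma(\w_\ga)$. An example in Section \ref{example} shows that the gluing cannot be omitted.

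Several tools are borrowed. The category $\CC$ is a window in the sense of \cite{HL,BFK}. We encode fundamental factorizations by null-homotopies, as in \cite{P,FK}, and handle them by mixed complexes, as in \cite{Pr,BRTV}. The proof of the metric axiom uses a linear case of Drinfeld's interpolation \cite{DG}. The formula of Theorem \ref{comparison} has the same shape as the one for Verlinde bundles in \cite{MOPPZ}. We do not construct higher coherences between the isomorphisms of Theorem \ref{main}, and we do not discuss the analytic theory of \cite{FJR}.

Section 1 sets up the homological language. The state category is defined in Section 2 and the functors in Section 3. The axioms are proved in Section 4, and Section 5 deals with Hochschild homology.

\medskip\noindent
{\it Notation and conventions}. The ground field is $\C$ and all functors are derived. Dg-categories are taken up to Morita equivalence, and generation allows cones and direct summands.

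The group $\Gm$ acts on $V=\C^n$ with coprime positive weights, and $\w$ is a polynomial of weight $d$ with an isolated critical point at $0$. We put $J=\exp(2\pi i/d)\in\Gm$ and $\zeta=\exp(\pi i/d)\in\Gm$; then $V^J=0$. We fix a finite group $G\subset GL(V)$ that contains $J$, commutes with $\Gm$ and preserves $\w$. The group $\Gamma=G\cdot\Gm$ rescales $\w$ by a character $\chi$ with kernel $G$. The restriction $\w_\ga=\w|_{V^\ga}$ has no critical points other than $0$, because $d\w$ is $\ga$-invariant at points of $V^\ga$.

\section{Matrix factorizations and mixed complexes}

\subsection{Modules over Koszul algebras}

Let $Y$ be a derived stack with a $\Gm$-action and a function $W$ of weight $d$. Let $K_W=\OO_Y[\epsilon]$, where $\epsilon$ has degree $-1$ and weight $d$, and $\partial\epsilon=W$. We write $D(Y,W)$ for the derived $\infty$-category of equivariant quasicoherent $K_W$-modules. A sheaf annihilated by $W$ is such a module, with $\epsilon=0$. A null-homotopy $\eta$ of $W$ gives an object $\OO_\eta\in D(Y,-W)$, namely $\OO_Y$ with $\epsilon$ acting as $-\eta$.

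The tensor product over $\OO_Y$ adds potentials and $R\Hom_Y$ subtracts them. These operations, as well as pull-backs and push-forwards, are computed on the underlying $\OO$-modules. Hence the base change, projection and K\"unneth formulas of \cite{BFN} apply, and isomorphisms can be detected after forgetting $\epsilon$.

If $\Gm$ acts trivially on $S$, an object of $D(S,0)$ is a \emph{mixed complex} $M=\bigoplus M_i$, graded by weight. We will always have $M_i=0$ for $i\ll0$. The \emph{realization} of $M$ is the complex
$$|M|=\Bigl(\prod_jM_{jd}[-2j],\ \partial+\epsilon\Bigr).$$
This is an exact functor which vanishes on the induced modules $K_0\ot M'$.

Call $M$ \emph{bounded} if, locally on $S$, the $M_i$ are perfect with Tor-amplitude in an interval independent of $i$. In that case only finitely many $j$ contribute to each cohomological degree. So on bounded mixed complexes the realization commutes with base change and with push-forward along proper flat quasi-finite maps. If all weights are divisible by $d$, it also commutes with tensor products.

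\subsection{Categories of matrix factorizations}

Let $Y=[U/H]$, where $U$ is a vector space with positive $\Gm$-weights and $H$ is a linear algebraic group acting linearly, commuting with $\Gm$ and preserving $W$. In all our cases $H$ has a given central element $J$ acting on $U$ as $J\in\Gm$ does; for a product we take the diagonal one. We consider only modules on which these two elements act in the same way.

Let $\MF(Y,W)$ be the idempotent completion of the quotient of the category of coherent $K_W$-modules by the perfect ones. This is the usual category of graded equivariant matrix factorizations: a module which is a finite complex of vector bundles corresponds to the factorization with differential $\partial+\epsilon$ (see \cite[Thm.\ 3.14]{PVst} and \cite{BRTV}). For example, $\MF([V/G],\w)=\MF_\Gamma(\w)$.

\begin{lem}\label{basic}
(i) One has $\Hom_{\MF}(E,F)=|R\Hom_Y(E,F)|$.

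(ii) The external product $\MF(Y,W)\ot\MF(Y',W')\to\MF(Y\times Y',W+W')$ is fully faithful.

(iii) If $H$ is reductive and $W$ has no critical points other than $0$, then $\MF(Y,W)$ is generated by irreducible representations placed at the origin.
\end{lem}

\begin{proof}
Morphisms of $K_W$-modules are the derived $\epsilon$-invariants of $R\Hom_Y(E,F)$. The resulting periodicity operator of degree $2$ has a perfect cone. It is locally nilpotent on morphisms from perfect modules, since $Y$ has finite cohomological dimension. So passing to the quotient inverts this operator, which gives (i). The mixed complexes in (i) are bounded and their weights are divisible by $d$, which gives (ii). For (iii) one argues as in \cite[Prop.\ 2.3.1]{PV}: by \cite[Cor.\ 5.3]{PVst} the category is generated by sheaves supported at the origin. The case $U=0$ is clear.
\end{proof}

\section{The state category}

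In this section $\ga\in G$ is an element of order $m$ with centralizer $Z\subset G$, and $\xi=\exp(2\pi i/m)$.

\subsection{Jets with poles}

For $a\in\frac1m\Z$ put $V_a=\ker(\ga-e^{2\pi ia})$. Let $N$ be the ordinary degree of the polynomial $\w$. Consider the space
$$U_\ga=\bigoplus_{-1<a<N}V_az^a$$
of series $x(z)=\sum_{a>-1}x_az^a$, $x_a\in V_a$, modulo the terms with $a\ge N$. The constant term of $\w(x(z))$ does not involve the discarded terms, so it defines a potential
$$W(x)=\Res\ \w(x(z))\,\frac{dz}z$$
on $U_\ga$. Let $U^+_\ga$ and $U^\flat_\ga$ be the sums of the terms with $a\ge0$ and with $|a|<1$, respectively.

The potential is preserved by $Z$ and by the \emph{rotations} $z^a\mapsto\lambda^{ma}z^a$, $\lambda\in\C^*$. Identifying the rotation by $\xi$ with $\ga$, we get a reductive group $H^0_\ga=(Z\times\C^*)/\mu_m$. The potential is also preserved by the unipotent group $H^u$ of substitutions $\varphi(z)=z+O(z^2)$ modulo $z^{N+2}$, which act by
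$$x(z)\mapsto(z\varphi'/\varphi)^{1/d}\cdot x(\varphi(z)).$$
Here the first factor acts through $\Gm$. We set
$$H_\ga=H^0_\ga\ltimes H^u,\qquad \UU=\coprod_{[\ga]}\,[U_\ga/H_\ga],$$
where $[\ga]$ runs over the conjugacy classes. We say that a vector has \emph{rotation weight} $k$ if $\lambda$ acts on it by $\lambda^{mk}$. Thus $V_az^a$ has rotation weight $a$, and the rotation weights of $\mathfrak h^u=\operatorname{Lie}H^u$ are positive integers.

\subsection{The window}

Let $\cA_{\ga,k}\subset\MF([V^\ga/H^0_\ga],\w_\ga)$ be the summand of rotation weight $k$. Restriction to $Z$ identifies it with the summand of $\MF([V^\ga/Z],\w_\ga)$ on which $\ga$ acts by $e^{2\pi ik}$. Hence
\begin{equation}\label{pieces}
\bigoplus_{0\le k<1}\cA_{\ga,k}=\MF([V^\ga/Z],\w_\ga).
\end{equation}
The inclusion $i:U^+_\ga\to U_\ga$ and the projection $p:U^+_\ga\to V^\ga$, $x\mapsto x_0$, are $H_\ga$-equivariant, and $i^*W=p^*\w_\ga$. The functor $\iota=i_*p^*$ preserves coherent and perfect modules, so it acts on matrix factorizations.

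\begin{defi}
The category $\CC_\ga\subset\MF([U_\ga/H_\ga],W)$ is generated by the $\iota(\cA_{\ga,k})$ with $0\le k<1$. The \emph{state category} is $\CC=\bigoplus_{[\ga]}\CC_\ga$. The \emph{unit} is $\unit=\OO_{U^+_J}\in\CC_J$.
\end{defi}

\begin{prop}\label{window}
(i) The functor $\iota$ is fully faithful on each $\cA_{\ga,k}$ and gives a semiorthogonal decomposition
$$\CC_\ga=\langle\cA_{\ga,0},\cA_{\ga,1/m},\ldots,\cA_{\ga,(m-1)/m}\rangle.$$

(ii) The restriction to $[U^\flat_\ga/H^0_\ga]$ is fully faithful on $\CC_\ga$.
\end{prop}

\begin{proof}
Take $E\in\cA_{\ga,k}$ and $F\in\cA_{\ga,l}$. By Lemma \ref{basic}(i) it suffices to compare the complexes $R\Hom$ of underlying $\OO$-modules. We use the Koszul resolution for $i$ and the Chevalley--Eilenberg complex for $H^u$. They give a finite filtration of $R\Hom_{[U_\ga/H_\ga]}(\iota E,\iota F)$ whose quotients are, up to shifts, the $H^0_\ga$-invariants of
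$$R\Hom_{V^\ga}(E,F)\ot\Sym\Bigl(\bigoplus_{0<a<N}V_az^a\Bigr)^\vee\ot{\bigwedge}\Bigl(\bigoplus_{-1<a<0}V_az^a\Bigr)\ot{\bigwedge}(\mathfrak h^u)^\vee .$$
The first factor has rotation weight $l-k$, and the generators of the other three have negative rotation weights. So there are no invariants for $l<k$, and only the first factor contributes for $l=k$. This proves (i).

Since $l-k<1$, neither $\mathfrak h^u$ nor the terms with $a\ge1$ ever contribute. Omitting them gives exactly the corresponding expression for $[U^\flat_\ga/H^0_\ga]$, which proves (ii).
\end{proof}

By Lemma \ref{basic}(ii) we can view $\CC^{\ot r}$ as a full subcategory of $\MF(\UU^r)$, where $\UU^r$ carries the sum of the potentials.

\subsection{The diagonal object}\label{diag}

Consider the twisted node $uv=t$ over $\C[t]/(t^m)$, with the action $(u,v)\mapsto(\xi u,\xi^{-1}v)$. Its coarse space is the undeformed node $zz'=0$, where $z=u^m$ and $z'=v^m$. A $V$-valued series $s$ with $s(\xi u,\xi^{-1}v)=\ga s(u,v)$ can be written uniquely as
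$$s=\sum_{a\ge0}s_au^{ma}+\sum_{a>0}s_{-a}v^{ma},\qquad s_a\in V_a\ot\C[t]/(t^m).$$
For $b\in\zeta Z$ consider its expansions $x(z)=s(u,t/u)$ and $y(z')=b\,s(t/v,v)$ on the two branches. Since $t^m=0$, all their exponents exceed $-1$. The pairs $(x,y)$ obtained in this way are precisely the solutions of
\begin{equation}\label{node}
y_{-a}=t^{ma}\,b\,x_a,\qquad x_{-a}=t^{ma}\,b^{-1}y_a\qquad(0\le a<1).
\end{equation}
For $a=0$ the two equations coincide. Put
$$F_\ga=(\Spec\C[t]/(t^m)\times\zeta Z)/\mu_m,$$
where the action $(t,b)\mapsto(\xi t,b\ga^{-1})$ is free. The equations \eqref{node} define a vector subbundle $\DD_\ga\subset F_\ga\times U_\ga\times U_{\ga^{-1}}$.

The group $H_\ga\times H_{\ga^{-1}}$ acts on $\DD_\ga$. Namely, $Z\times Z$ translates $b$, the function $t$ has rotation weights $(\frac1m,\frac1m)$, and the unipotent radicals act trivially on $F_\ga$. To see that $H^u$ preserves \eqref{node}, note that it fixes $x_a$ for $a\le0$. For $0<a<1$ it changes $x_a$ by a linear function of $x_{a-1}$, and $t^{ma}x_{a-1}=0$ on $\DD_\ga$.

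The series $\w(s)$ is $\mu_m$-invariant, so it is a function on the coarse node and has the same constant term on both branches. As $\chi(b)=-1$, we get $W(x)+W(y)=0$ on $\DD_\ga$.

\begin{defi}
Let $\mathfrak D=\coprod_{[\ga]}[\DD_\ga/H_\ga\times H_{\ga^{-1}}]$. The \emph{diagonal object} $\Delta\in\MF(\UU^2)$ is the push-forward of $\OO_{\mathfrak D}$ along the finite map $\mathfrak D\to\UU^2$.
\end{defi}

The equations \eqref{node} show that $\Delta$ is symmetric.

\begin{lem}\label{filtration}
The object $\Delta$ has a finite filtration with quotients $(\iota\boxtimes\iota)\Delta_{\ga,k}$, $0\le k<1$, where $\Delta_{\ga,k}\in\cA_{\ga,k}\ot\cA_{\ga^{-1},k}$ and, under \eqref{pieces},
$$\bigoplus_k\Delta_{\ga,k}=\bigoplus_{b\in\zeta Z}\OO_{\{y_0=bx_0\}}.$$
In particular, $\Delta\in\CC\ot\CC$.
\end{lem}

\begin{proof}
Filter by the powers $t^{mk}$. Modulo $t$ the equations \eqref{node} say that $x$ and $y$ have no poles and $y_0=bx_0$, while $t^{mk}$ has rotation weights $(k,k)$. This gives the quotients and the formula. By Lemma \ref{basic}(iii), any factorization on $V^\ga\times V^\ga$ of rotation weights $(k,k)$ lies in $\cA_{\ga,k}\ot\cA_{\ga^{-1},k}$.
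\end{proof}

\section{Functors from $\Gamma$-spin curves}

\subsection{Spin structures and their sections}

Let $\pi:C\to S$ be a family of proper nodal curves with marked points $p_1,\ldots,p_r$. We assume neither stability nor connectedness. A \emph{$\Gamma$-spin structure} on $C$ consists of a balanced twisted curve with coarse space $C$, a $\Gamma$-bundle $P$ on it with representable classifying map, and an isomorphism $\chi_*P\simeq\omega^{\log}$. We do not choose sections of the marked gerbes.

Spin structures are the twisted stable maps to the gerbe $C\times_{B\Gm}B\Gamma$ that lie over the identity of $C$. So they form a Deligne--Mumford stack $\cS_C$, proper over $S$ \cite{AV}. \'Etale locally on $C$, a $d$th root of $\omega^{\log}$ identifies them with admissible $G$-covers. Therefore $\cS_C$ is \'etale over the stack of twisted curves with coarse space $C$. By \cite{Ol} it has \'etale charts $t_e^{m_e}=q_e$ over $S$, where $q_e$ is the smoothing parameter of a node and $m_e$ is the order of the monodromy there. In particular, $\cS_C\to S$ is flat and quasi-finite.

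Let $\VV$ be the push-forward of $P\times_\Gamma V$ to the coarse curve over $\cS_C$. It is flat over $\cS_C$ and commutes with base change. At a marked point with monodromy $\ga$, choose a coordinate $u=z^{1/m}$ and a trivialization of $P$ on the $u$-disc that induces $dz/z$ and has monodromy $\ga$. Sections of $\VV$ then become series $\sum_{a\ge0}x_az^a$ with $x_a\in V_a$. Define sheaves
$$\VV'\subset\VV\subset\VV^\sharp$$
by requiring $a>0$ for $\VV'$, and allowing $a>-1$ for $\VV^\sharp$, at all the marked points. Since $\chi$ is \'etale, two of the above choices differ by a change of coordinate and an element of the centralizer of $\ga$. Thus each marked point gives an $H_\ga$-torsor over $\cS_C$, and the associated bundle with fiber $U_\ga$ is the bundle of jets of $\VV^\sharp$.

Let $X_C=\Spec\Sym(R\pi_*\VV^\sharp)^\vee$ be the derived total space of $R\pi_*\VV^\sharp$ over $\cS_C$. The group $\Gm$ acts along its fibers, and we have equivariant maps
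$$S\xleftarrow{\ f\ }X_C\xrightarrow{\ \ev\ }\UU^r.$$

\subsection{Construction of the functors}

Put $D=N(p_1+\ldots+p_r)$. The polynomial $\w$ gives maps of sheaves $\Sym^j\VV^\sharp\to\omega_C(D)$, and hence a morphism from $X_C$ to the total space of $R\pi_*\omega_C(D)$. The pull-back of the potential of $\UU^r$ is the composition of this morphism with the sum of residues
$$\Res:R\pi_*\omega_C(D)\to\pi_*(\omega_C(D)/\omega_C)\to R\pi_*\omega_C[1]\to\OO_S.$$
The last arrow is the trace. The first two are consecutive arrows of an exact triangle, so $\Res$ has a canonical null-homotopy $\tau$. It is compatible with base change and with enlarging $D$.

\begin{lem}\label{unique}
Suppose that a null-homotopy of $\Res$ extends, \'etale locally on $S$, to $R\pi_*\omega_C(D')$ for some divisor $D'\ge D$ in the smooth locus that meets every connected component of the fibers. Then it is uniquely isomorphic to $\tau$.
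\end{lem}

\begin{proof}
By duality, $R\Hom(R\pi_*\omega_C(D),\OO_S)=R\Gamma(C,\OO(-D))[1]$. So the null-homotopies form a discrete torsor under $\pi_*\OO(-D)$. The difference between the given one and $\tau$ comes locally from $\pi_*\OO(-D')=0$.
\end{proof}

Let $\eta$ be the pull-back of $\tau$ to $X_C$. For a coherent module $E$ on $\UU^r$ we set
\begin{equation}\label{functor}
M_C(E)=f_*(\ev^*E\ot\OO_\eta)\in D(S,0),\qquad\Phi_C(E)=|M_C(E)|.
\end{equation}
Locally on $\cS_C$ we can represent $R\pi_*\VV^\sharp$ by a two-term complex of vector bundles $[A\to B]$ with positive weights. Then $\OO_{X_C}$ is a Koszul complex on $\tot(A)$. Since $E$ is perfect as an $\OO$-module, $M_C(E)$ is bounded. Its weights are divisible by $d$, because $J$ is an automorphism of every spin structure. If $E$ is induced, then so is $M_C(E)$.

It follows that $\Phi_C$ is defined on $\MF(\UU^r)$, commutes with base change, and takes disjoint unions of curves to tensor products.

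\begin{prop}\label{finite}
The functor $\Phi_C$ sends $\CC^{\ot r}$ to perfect complexes.
\end{prop}

\begin{proof}
Passing to a versal family, we may assume that $S$ is smooth. It then suffices to show that the cohomology of $\Phi_C(E)$ is bounded and coherent. By Lemma \ref{basic}(iii) we may take $E=\boxtimes\,\iota(\rho_i)$, where the $\rho_i$ are representations placed at the origin. By base change, we can replace $X_C$ in \eqref{functor} by the total space of $R\pi_*\VV'$, and $\ev^*E$ by a vector bundle from $\cS_C$.

Locally write $R\pi_*\VV'=[A\xrightarrow{\beta}B]$. Then $\eta$ is a section $\alpha$ of $B^\vee$ on $\tot(A)$ with $\langle\alpha,\beta\rangle=0$. The folding of the realization is a summand of the push-forward of a sum of copies of the Koszul factorization $\{-\alpha,\beta\}$. The cohomology of the latter is coherent on $\tot(A)$ and is supported on $\alpha=\beta=0$. So it remains to see that this locus is the zero section.

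Here we follow \cite[Prop.\ 4.1.1]{PV}. A point with $\beta=0$ is a section $s$ of $\VV'$ on a fiber of $\pi$. The functional $\alpha(s)$ is the composition $B\to H^1(\VV')\to H^1(\omega_C)\to\C$ induced by $d\w(s):\VV'\to\omega_C$. If it vanishes, then $d\w(s)=0$ by Serre duality. Since the critical point of $\w$ is isolated, $s=0$.
\end{proof}

\section{The categorical field theory}

\subsection{Statement of the theorem}

Let $\Phi_{g,r}:\CC^{\ot r}\to D^b(\M_{g,r})$ be the functor \eqref{functor} for the universal stable curve. Let
$$\rho_{\rm tree}:\M_{g_1,r_1+1}\times\M_{g_2,r_2+1}\to\M_{g,r},\qquad\rho_{\rm loop}:\M_{g-1,r+2}\to\M_{g,r}$$
be the gluing maps, and let $\theta:\M_{g,r+1}\to\M_{g,r}$ be the forgetful map.

\begin{thm}\label{main}
For every pair $(\w,G)$ as in the Introduction, the dg-category $\CC$ is smooth and proper, the functors $\Phi_{g,r}$ are equivariant under permutations of the marked points, and there are isomorphisms of functors
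\begin{align}
\rho_{\rm tree}^*\Phi_{g,r}(E\boxtimes E')&\simeq(\Phi_{g_1,r_1+1}\boxtimes\Phi_{g_2,r_2+1})(E\boxtimes\Delta\boxtimes E'),\label{tree}\\
\rho_{\rm loop}^*\Phi_{g,r}(E)&\simeq\Phi_{g-1,r+2}(E\boxtimes\Delta),\label{loop}\\
\theta^*\Phi_{g,r}(E)&\simeq\Phi_{g,r+1}(E\boxtimes\unit).\label{tail}
\end{align}
The pairing $\langle E,F\rangle=\Phi_{0,3}(E\boxtimes F\boxtimes\unit)$ is inverse to $\Delta$, that is,
\begin{equation}\label{metric}
(\langle E,-\rangle\ot\mathrm{id})(\Delta)\simeq E
\end{equation}
functorially in $E\in\CC$.
\end{thm}

Equivariance is clear from the construction. The remaining assertions are proved in the next three subsections.

For a smooth proper Deligne--Mumford stack with projective coarse space, write $\hkr:HH_*\to H^*$ for the Hochschild--Kostant--Rosenberg map of \cite[Sec.\ 5.1]{PV}. Applying $K_0$ or $HH_*$ to Theorem \ref{main} and using Proposition \ref{window}(i), we obtain the following.

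\begin{cor}
The maps $K_0(\CC^{\ot r})\to K_0(\M_{g,r})$ satisfy the identities \eqref{tree}--\eqref{metric}. The maps $\hkr\circ(\Phi_{g,r})_*$ form a CohFT with unit on
$$HH_*(\CC)=\bigoplus_{[\ga]}HH_*\bigl(\MF([V^\ga/Z_G(\ga)],\w_\ga)\bigr).$$
\end{cor}

\subsection{Behavior under gluing}\label{gluing}

Both \eqref{tree} and \eqref{loop} follow from the next statement.

\begin{prop}\label{glue}
Let $C\to S$ be obtained from $\wt C\to S$ by gluing two marked points $p_\pm$ into a node $o$. Then $M_C(E)\simeq M_{\wt C}(E\boxtimes\Delta)$ functorially in $E$.
\end{prop}

\begin{proof}
{\bf Step 1}. We compare spin structures. Take one on $C$, after any base change. The node $o$ is not smoothed, so near it the twisted curve has a chart $uv=t$ with $t^m=0$. On this chart $P$ has a trivialization with some monodromy $\ga$ that induces $dz/z=-dz'/z'$. Removing the node leaves two punctured discs with the standard spin structures of monodromies $\ga$ and $\ga^{-1}$. These extend uniquely over $p_\pm$, and we get a morphism $\cS_C\to\cS_{\wt C}$.

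To find its fibers, fix a spin structure on $\wt C$, with coordinates and trivializations at $p_\pm$ of monodromies $\ga^{\pm1}$. By formal gluing for admissible $G$-covers, a preimage is the same as a spin structure on the formal node together with identifications of its two punctured branches with the given ones. Use the first identification to normalize $u$ and the trivialization of $P$. What remains is the parameter $t$ and the element $b\in\Gamma$ that compares the trivializations on the second branch. This element commutes with $\ga$ and satisfies $\chi(b)=-1$, so $b\in\zeta Z$. The coordinate $v$ is determined up to $\mu_m$, and replacing it by $\xi v$ replaces $(t,b)$ by $(\xi t,b\ga^{-1})$.

So the fiber is $F_\ga$. Changes of the charts at $p_\pm$ act on it as in Section \ref{diag}. In particular, a substitution $u\mapsto u\,c(z)$ with $c(0)=1$ acts trivially, since it extends to the automorphism $(u\,c(z),v/c(z))$ of the node, which is the identity on the second branch. Thus $\cS_C\to\cS_{\wt C}$ is the bundle with fiber $F_\ga$ associated with the torsors at $p_\pm$.

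{\bf Step 2}. We compare sections. Let $\nu:\wt C\to C$ be the gluing map. By the description \eqref{node} of sections on a twisted node, there is an exact sequence over $\cS_C$
$$0\to\VV^\sharp_C\to\nu_*\VV^\sharp_{\wt C}\to o_*\bigl((U_\ga\oplus U_{\ga^{-1}})/\DD_\ga\bigr)\to0,$$
whose last term is twisted by the torsors at $p_\pm$. Applying $R\pi_*$ and using Step 1, we obtain an isomorphism with the derived fiber product
\begin{equation}\label{square}
X_C\simeq X_{\wt C}\times_{\UU^2}\mathfrak D,
\end{equation}
compatible with the evaluations at the other marked points.

{\bf Step 3}. We compare null-homotopies. By \eqref{square}, base change and the projection formula,
$$M_{\wt C}(E\boxtimes\Delta)\simeq f_*(\ev^*E\ot\OO_{\eta'}).$$
Here $\eta'$ is obtained from the null-homotopy for $\wt C$ and from the vanishing of $W(x)+W(y)$ on $\mathfrak D$. This vanishing comes from an identity between maps of sheaves: $\w$ sends $\VV_C^\sharp$ to the subsheaf $\omega_C(D)\subset\nu_*\omega_{\wt C}(D+Np_++Np_-)$, on which $\Res_{p_+}+\Res_{p_-}$ is zero. Hence $\eta'$ is the pull-back of the restriction of $\tau_{\wt C}$ to $R\pi_*\omega_C(D)$. This restriction extends to any larger $D$, so it equals $\tau_C$ by Lemma \ref{unique}. Thus $\eta'=\eta$.
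\end{proof}

\subsection{Forgetting a marked point}\label{tails}

The pull-back by $\theta$ of the universal curve is obtained from the universal curve over $\M_{g,r+1}$ by three operations. One drops the last marking, contracts the rational bridges between two nodes, and contracts the rational tails carrying one marked point. To prove \eqref{tail} we show that none of them changes the functor. In each case the null-homotopies agree by Lemma \ref{unique}.

\medskip\noindent
{\bf Step 1}. Let $p$ be an additional marked point on $C$. Since $\chi(z^{1/d})\,dz/z=dz$, multiplication by $z^{1/d}\in\Gm$ identifies spin structures on $(C,p)$ having monodromy $J$ at $p$ with spin structures on $C$. It also identifies the sheaves $\VV$. By base change, inserting $\unit=\OO_{U_J^+}$ replaces $\VV^\sharp$ by $\VV$ near $p$. Hence $\Phi_{(C,p)}(E\boxtimes\unit)\simeq\Phi_C(E)$.

\medskip\noindent
{\bf Step 2}. Let $C'\to C$ contract rational bridges. The bundle $\omega^{\log}$ is trivial near a bridge, so there we are dealing with admissible $G$-covers. These are pulled back along a contraction $c$ of twisted curves with $Rc_*\OO=\OO$ (see \cite[Sec.\ 9]{AV}, \cite[Sec.\ 8.1]{AGV}). We get a morphism $\kappa:\cS_{C'}\to\cS_C$, and $X_{C'}$ is the base change of $X_C$. If $q_1,q_2$ are the smoothing parameters of the two nodes of the bridge, then $\kappa$ is locally
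$$[\Spec\OO_S[t_1,t_2]/(t_1^m-q_1,t_2^m-q_2)\,/\mu_m]\to\Spec\OO_S[t]/(t^m-q_1q_2),$$
where $t=t_1t_2$ and $\mu_m$ acts antidiagonally. Thus $R\kappa_*\OO=\OO$, and the projection formula gives $M_{C'}\simeq M_C$.

\medskip\noindent
{\bf Step 3}. Let $\Theta=[\A^1/\C^*]$ and let $p$ be a marked point of $C$. Let $C^\Theta\to S\times\Theta$ be the blow-up of $C\times\Theta$ along $p\times\{0\}$. The tails in question are obtained from this family by base change, using the maps to $\Theta$ given by the divisors $p_{r+1}=p_i$. So it is enough to show that $\Phi_{C^\Theta}\simeq\mathrm{pr}^*\Phi_C$, where $\mathrm{pr}:S\times\Theta\to S$.

The functor $\mathrm{pr}^*$ is fully faithful, because $R\Gamma(\Theta,\OO)=\C$. We claim that $\Phi_{C^\Theta}$ takes values in its image. This can be checked when the object inserted at $p$ is $\iota(E)$ with $E\in\cA_{\ga,k}$. Then we can use $\VV$ in place of $\VV^\sharp$ near $p$.

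On the locus of monodromy $\ga$ we have $\cS_{C^\Theta}=\cS_C\times\Theta_m$, where $\Theta_m\to\Theta$ is the $m$th root stack at $0$. Indeed, the twisted curve is the blow-up of the old one along the marked gerbe over $0\in\Theta_m$, and $P$ is pulled back. This changes neither the complex of sections nor the evaluation $x_0$. The $H^0_\ga$-torsor changes only by a rotation: the cotangent line at $p$ is twisted by the divisor $[0]\subset\Theta$. Hence, before the push-forward to $S\times\Theta$, our mixed complex is the pull-back of the one for $C$ tensored with $\OO(k[0])$. Since $0\le k<1$, the push-forward of this line bundle from $\Theta_m$ to $\Theta$ is $\OO_\Theta$. This proves the claim.

It follows that $\Phi_{C^\Theta}\simeq\mathrm{pr}^*\Phi'$, where $\Phi'=\mathrm{pr}_*\Phi_{C^\Theta}$. Restricting to the open point of $\Theta$ gives $\Phi'\simeq\Phi_C$. \qed

\subsection{The metric}

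We use the notation of Section 2. By Step 1 above, the pairing is the functor associated with the curve $(\mathbb P^1,0,\infty)$. Its spin structures with monodromy $\ga$ at $0$ form the stack $BZ$. The sheaf $\VV^\sharp$ has no $H^1$, and its sections are the Laurent polynomials $x\in U^\flat_\ga$. The jet of such a section at $0$ is $x$, and its jet at $\infty$ has coefficients $\zeta x_{-a}$.

Let $\mathcal Y$ be the quotient by $(t,b)\mapsto(\xi t,b\ga)$ of the subscheme of $\A^1\times Z\times U^\flat_\ga\times U^\flat_\ga$ given by
\begin{equation}\label{interp}
b\,x_a=t^{ma}y_a,\qquad y_{-a}=t^{ma}\,b\,x_{-a}\qquad(0\le a<1).
\end{equation}
It is flat over the line with coordinate $q=t^m$ and carries an action of $H^0_\ga\times H^0_\ga$. Over $q\ne0$ it is the graph of the action of $H^0_\ga$ on $U^\flat_\ga$. In particular, $W(x)=W(y)$ on $\mathcal Y$. By \eqref{node}, its fiber over $q=0$ is the transversal pull-back of $\DD_{\ga^{-1}}$ along the product of the evaluation at $\infty$ and the inclusion $U^\flat_\ga\subset U_\ga$.

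For a coherent module $E$ on $[U^\flat_\ga/H^0_\ga]$ put $Q(E)=(y_*x^*E)^Z$, where $Z$ lies in the first copy of $H^0_\ga$. The residual action of $H^0_\ga/Z\simeq\C^*$ gives a grading $Q(E)=\bigoplus Q_j(E)$ with $\deg q=1$. Write $Q(E)/q$ for the cone of $q$, and $T(E)$ for the left-hand side of \eqref{metric}. For $E,F\in\CC_\ga$ we have
\begin{equation}\label{test}
\Hom_\CC(F,T(E))\simeq\bigl|R\Hom_{[U^\flat_\ga/H^0_\ga]}(F,Q(E)/q)\bigr|.
\end{equation}
Indeed, both sides are values at $\Delta$ of exact functors on $\CC\ot\CC$. These functors agree on external products by Proposition \ref{window}(ii) and the K\"unneth formula.

The description of $\mathcal Y$ over $q\neq0$ shows that $Q(E)[q^{-1}]_0=E$. So there are natural maps
\begin{equation}\label{roof}
Q(E)/q\longleftarrow Q_0(E)\longrightarrow E.
\end{equation}
Suppose that $E=\iota(E')$, where $E'$ has rotation weight $k\in[0,1)$. The coordinates $x_{-a}$ with $a>0$ and $y_a$ with $a\ge0$ are free on $\mathcal Y$, and $x^*E$ is supported where the former vanish. There $y$ has no poles and $x_0=b^{-1}y_0$. Hence $Q(E)=(\C[t]\ot E)^{\mu_m}$. The summand $t^j\ot E$ has rotation weight $k-j/m$ for the first copy of $H^0_\ga$, and it is invariant exactly when this weight is an integer. Therefore
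$$Q(E)=t^{mk}\C[q]\ot E,\qquad Q_0(E)=t^{mk}\ot E,$$
and both maps \eqref{roof} are isomorphisms.

Now apply $|R\Hom(F,-)|$ to \eqref{roof}. The three resulting bifunctors vanish when $E$ or $F$ is induced, so they descend to matrix factorizations. The maps between them are isomorphisms for the generators $E$, and hence on all of $\CC_\ga$. By \eqref{test} and the Yoneda lemma, $T\simeq\mathrm{id}$. This is \eqref{metric}.

Since $\Delta$ and the pairing are symmetric, \eqref{metric} shows that $\CC$ is dualizable in the Morita category. Dualizable dg-categories are smooth and proper \cite[Sec.\ 5]{CT}. This completes the proof of Theorem \ref{main}. \qed

\section{Passing to Hochschild homology}

From now on $G$ is diagonal. In \cite[Sec.\ 4.2]{PV} the complex $R\pi_*\VV=\bigoplus_jR\pi_*L_j$ on the stack $\cS^{\rm rig}$ of rigidified spin curves is represented by $\beta:A\to B$. The fundamental functor is
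\begin{equation}\label{pv}
E\mapsto p_*\bigl(\{-\alpha_{\w},\beta\}\ot\ev^*E\bigr)\in D^b_G(\cS^{\rm rig}),
\end{equation}
where $p$ is the projection from $\tot(A)$ and $\ev$ takes values in $\prod V^{\ga_i}$. It induces an $R$-multilinear map $\phi_g$ with values in $H^*(\cS^{\rm rig})\ot R$. One sets $\Lambda^R_g=(\deg\st)^{-1}\st_*\phi_g$, where $\st$ is the projection to $\M_{g,r}$.

\subsection{Comparison with the Polishchuk--Vaintrob theory}

By Proposition \ref{window} and \eqref{pieces}, we have $HH_*(\CC)=\HH(\w,G)$. Let $\mathbf k$ be the operator that multiplies $HH_*(\cA_{\ga,k})$ by $k$, and put $T_k=\sum_\ga\ch(\Delta_{\ga,k})$. Let $\tr:R\to\C$ be the coefficient of the trivial character, and set
$$\Omega_g=|G|^{2g}\,\tr\circ\Lambda^R_g.$$

\begin{thm}\label{comparison}
For $a_1,\ldots,a_r\in\HH(\w,G)$ the class $\hkr(\Phi_{g,r})_*(a_1\ot\ldots\ot a_r)$ equals
$$\sum_{\Upsilon}\frac1{|\Aut\Upsilon|}\,\gl_{\Upsilon*}\Bigl(\bigotimes_v\Omega_{g(v)}\Bigr)\Bigl(\bigotimes_ie^{\mathbf k\psi_i}a_i\ot\bigotimes_e\sum_k\frac{1-e^{k(\psi_e+\psi'_e)}}{\psi_e+\psi'_e}\,T_k\Bigr).$$
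The sum is over stable graphs $\Upsilon$, with vertices $v$, edges $e$ and gluing maps $\gl_\Upsilon$.
\end{thm}

In the notation of \cite{PPZ} this is the action of the $R$-matrix $\exp(-\mathbf kz)$ on $\Omega$. The action of $\exp(\mathbf kz)$ recovers $\Omega$, and $\Omega$ determines $\Lambda^R$ by $R$-linearity.

\begin{proof}
We will freely apply identities between Chern characters to Hochschild classes. This is justified as follows. By \cite{BLS}, the derived category of a smooth proper Deligne--Mumford stack $\mathcal X$ is admissible in that of a smooth projective variety $Y$. So every class in $HH_*(\mathcal X)$ is the image of some $y\in HH_*(Y)$ under a kernel $K\in D^b(Y\times\mathcal X)$. By \cite[Thm.\ 1.2]{MS}, applied on a smooth projective cover of $\mathcal X$, its image under $\hkr$ is $\mathrm{pr}_*(\ch(K)\,y\operatorname{Td}_Y)$. The identities used below hold on $Y\times\mathcal X$, so we can apply them to $K$.

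Let $\ell$ be the exponent of $G$. Let $\kappa:\fM\to\M_{g,r}$ be the smooth stack obtained by extracting the $\ell$th root of each local branch of the boundary \cite{Ol}. Let $\cS^\ell$ be the normalization of the pull-back to $\fM$ of the stack $\cS$ of spin structures. The charts $t_e^{m_e}=q_e$ show that $\cS^\ell$ is a root stack over $\cS$ and is \'etale over $\fM$. So $\Phi_{g,r}=\kappa_*\Psi$, where $\Psi$ is defined by \eqref{functor} with $\cS^\ell\to\fM$ in place of $\cS\to\M_{g,r}$.

{\bf Step 1}. We claim that
\begin{equation}\label{vertex}
\hkr\Psi_*(a_1\ot\ldots\ot a_r)=\Omega_g(e^{\mathbf k\psi_1}a_1,\ldots,e^{\mathbf k\psi_r}a_r).
\end{equation}
Insert objects $\iota(E_i)$ with $E_i\in\cA_{\ga_i,k_i}$, so that $\VV^\sharp$ can be replaced by $\VV$. Pass to the finite \'etale cover of $\cS$ on which the $H^0_{\ga_i}$-torsors are reduced to the rotation subgroups. This cover maps to $\cS^{\rm rig}$. On it the pull-back of $E_i$ is the one used in \eqref{pv}, tensored with the $k_i$th power of the cotangent line.

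The section $\alpha_{\w}$ is constructed in \cite[Sec.\ 4.2, Steps 1--3]{PV} as a chain-level form of the null-homotopy given by the trace. So it represents $\eta$. Hence on this cover our complex is \eqref{pv} tensored with these powers of the cotangent lines. The group $G$ in \eqref{pv} acts as the automorphism group of the spin structure.

For fixed monodromies, $\cS^\ell$ is either empty or a $G$-gerbe over a finite \'etale cover of $\fM$ of degree $|G|^{2g}$ \cite[Prop.\ 3.3.1]{PV}. So the Chern character of a push-forward to $\fM$ is $|G|^{2g}$ times the normalized push-forward of the Chern character of the $G$-invariant part. Normalized push-forwards do not change on passing to covers, and \eqref{vertex} follows.

{\bf Step 2}. The reduced stratum of $\fM$ associated with $\Upsilon$ is a gerbe over $\prod_v\fM_v$, with one factor $\mu_\ell$ for each edge. Let $\nu_e$ be the normal bundle of the branch $e$, so that $\ell\,c_1(\nu_e)=\delta_e:=-\psi_e-\psi'_e$. For a complex $F$ on $\fM$ and numbers $k_e\in[0,1)\cap\frac1\ell\Z$, let $F_{(k_e)}$ be the summand of its restriction on which the gerbe acts as it does on $\bigotimes\nu_e^{\ell k_e}$.

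The line bundle $\nu_e^{-\ell k}$ is $I_e^{\ell k}/I_e^{\ell k+1}$, where $I_e$ is the ideal of the branch. Its push-forward from $\cS^\ell$ to $\cS$ is $(t_e^{m_ek})/(t_e^{m_ek+1})$ if $m_ek\in\Z$, and zero otherwise. Repeat the proof of Proposition \ref{glue} with $\OO_{\mathfrak D}$ replaced by this quotient. It shows that $\Psi(E)_{(k_e)}\ot\bigotimes\nu_e^{-\ell k_e}$ is the value of $\boxtimes_v\Psi_v$ on $E$ and on the objects $\bigoplus_\ga(\iota\boxtimes\iota)\Delta_{\ga,k_e}$ placed at the edges.

By \eqref{vertex}, the factors $e^{k_e(\psi_e+\psi'_e)}$ on the two sides cancel. So the class of $\Psi_{(k_e)}$ is
$$\Bigl(\bigotimes_v\Omega_{g(v)}\Bigr)\Bigl(\bigotimes_ie^{\mathbf k\psi_i}a_i\ot\bigotimes_eT_{k_e}\Bigr).$$

{\bf Step 3}. It remains to substitute this into the formula
$$\ch(\kappa_*F)=\sum_\Upsilon\frac1{|\Aut\Upsilon|}\gl_{\Upsilon*}\sum_{(k_e)}\ch(F_{(k_e)})\prod_e\frac{e^{-k_e\delta_e}-1}{\delta_e},$$
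which follows from To\"en's Riemann--Roch theorem \cite{To}. Indeed, the components of the inertia stack of $\fM$ that lie over the untwisted sector of $\M_{g,r}$ are the strata with a nontrivial element of $\mu_\ell$ at each edge. The Todd and normal factors are products over the branches. For one branch and the summand $k$, the contributions of all $\varrho\in\mu_\ell$ add up to
$$\frac1\ell\sum_{\varrho\in\mu_\ell}\varrho^{\ell k}\,\frac{1-e^{-\delta}}{1-\varrho^{-1}e^{-\delta/\ell}}=e^{-k\delta}.$$
Here the term $\varrho=1$ is the ratio of the Todd classes. The constant term $1$ belongs to the larger stratum, and the rest is the push-forward of $(e^{-k\delta}-1)/\delta$ from the branch.
\end{proof}

\subsection{The components of the CohFT}

For $h=(h_1,\ldots,h_n)\in G$ let $\pi_h:R\to\C$ be the evaluation at $h$, and let $e_h\in R$ be the corresponding idempotent. The theory $\Lambda^R$ is the sum of its components $\pi_h\Lambda^R$. Up to a Todd class and a constant, $\pi_1\phi_g$ is the class defining the reduced theory of \cite{PV}. We now express the other components through classes of this kind, by the usual concentration argument (cf.\ \cite{Th}).

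Let $\phi^h_g$ be the map induced by \eqref{pv} for the pair $(V^h,\w_h)$, on the same stack $\cS^{\rm rig}$. We write $\lambda_s=\sum_i s^i\bigwedge^i$.

\begin{thm}\label{components}
There is an isomorphism $e_h\HH(\w,G)\to e_1\HH(\w_h,G)$, $a\mapsto\bar a$, preserving the sectors $\ga$, such that
$$\pi_h\phi_g(a_1,\ldots,a_r)=\pi_1\phi^h_g(\bar a_1,\ldots,\bar a_r)\prod_{j:\,h_j\ne1}\ch\bigl(\lambda_{-1/h_j}(R\pi_*L_j)^\vee\bigr)^{-1}.$$
\end{thm}

\begin{proof}
Write $A=A^h\oplus A'$ and $B=B^h\oplus B'$, where $A^h$ and $B^h$ are the $h$-invariants. Consider the functor obtained from \eqref{pv} by restricting to $\tot(A^h)$ before pushing forward. The Koszul resolution of $\OO_{\tot(A^h)}$ gives it a filtration whose quotients are \eqref{pv} tensored with $\bigwedge^iA'^\vee[i]$.

On the other hand, $h$ acts trivially on $\tot(A^h)$ and $\chi(h)=1$, so the components of $\alpha_{\w}$ and $\beta$ along $B'$ vanish there. The remaining components involve only the monomials of $\w_h$. So our functor is also the restriction to $V^h$, followed by \eqref{pv} for $\w_h$, tensored with $\bigoplus_i\bigwedge^iB'^\vee[i]$. Thus
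$$\ch_G\lambda_{-1}(A'^\vee)\cdot\phi_g(a_1,\ldots,a_r)=\ch_G\lambda_{-1}(B'^\vee)\cdot\phi^h_g(\operatorname{res}a_1,\ldots,\operatorname{res}a_r)$$
in $H^*(\cS^{\rm rig})\ot R$. After applying $\pi_h$ the first factor has a nonzero constant term. Dividing by it gives the stated product.

On the sector $\ga$, the composition of $\operatorname{res}$ with the push-forward is multiplication by $\lambda_{-1}(V^\ga/V^\ga\cap V^h)^\vee\in R$, which is invertible on the $e_h$-component. So $\operatorname{res}$ is injective on this component. Its source and target are both isomorphic to the $G$-invariants of the twisted Milnor ring of $\w|_{V^\ga\cap V^h}$ \cite[Thm.\ 2.6.1]{PV}. Hence it is bijective.

Finally, $h$ acts trivially on $V^h$, so the categories of factorizations there split according to the eigenvalues of $h$. Let $\sigma$ multiply the Hochschild homology of each summand by its eigenvalue. Then $\sigma$ maps the $e_h$-component onto the $e_1$-component, and $\pi_h\phi^h_g=\pi_1\phi^h_g\circ\sigma^{\ot r}$. We take $\bar a=\sigma(\operatorname{res}a)$.
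\end{proof}

\subsection{An example: the singularity $A_2$}\label{example}

We show that \eqref{tree} fails if $\Delta$ is replaced by its associated graded object, that is, by the ordinary diagonal of Lemma \ref{filtration}.

Let $\w=x^3$ and $G=\langle J\rangle$. For $\ga\ne1$ let $E_{\ga,k}\in\CC_\ga$ be the image under $\iota$ of a character of rotation weight $k$. Let $C=C_1\cup C_0$, where $C_1$ is a smooth elliptic curve and $C_0$ is a smooth rational curve with three marked points. Insert $E=E_{J^2,1/3}\boxtimes E_{J^2,0}\boxtimes E_{J^2,0}$. The monodromy at the node is then $J$ on $C_1$ and $J^2$ on $C_0$.

On $C_0$ we have $\VV=\OO(-2)$, and the Koszul complex has a basis $1,e'$, where $e'$ is dual to $H^1$. On $C_1$ the bundle $\VV$ is a point of order dividing $3$ in the Jacobian. If it is nontrivial, the Koszul complex is spanned by $1$. If it is trivial, we get the factorization $\{-3x^2,0\}$, whose cohomology has a basis $e,xe$.

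The insertion $E$ selects the monomials of degree $2$ modulo $3$ in $x,e,e'$. So with the ordinary diagonal the right-hand side of \eqref{tree} has two-dimensional cohomology at $C$. It is spanned by $t\,ee'$ and $t^2xe$, which correspond to $k=1/3$ and $k=2/3$ at the node.

For the true diagonal we have the equation $y_{-1/3}=t\,b\,x_{1/3}$ from \eqref{node}. The polar coefficient $y_{-1/3}$ maps isomorphically onto $H^1(\OO(-2))$, so $\partial e'$ is a nonzero multiple of $tx$. The two classes cancel, and $\Phi_C(E)=0$.

\begin{thebibliography}{CFGKS}
\small
\bibitem[AGV]{AGV} D. Abramovich, T. Graber, A. Vistoli, {\it Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem[AV]{AV} D. Abramovich, A. Vistoli, {\it Compactifying the space of stable maps}, J. Amer. Math. Soc. 15 (2002).
\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, {\it Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).
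\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis, D. Nadler, {\it Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BLS]{BLS} D. Bergh, V. Lunts, O. Schn\"urer, {\it Geometricity for derived categories of algebraic stacks}, arXiv:1601.04465.
\bibitem[BRTV]{BRTV} A. Blanc, M. Robalo, B. To\"en, G. Vezzosi, {\it Motivic realizations of singularity categories and vanishing cycles}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem[CFGKS]{CFGKS} I. Ciocan-Fontanine, D. Favero, J. Gu\'er\'e, B. Kim, M. Shoemaker, {\it Fundamental factorization of a GLSM, Part I: Construction}, arXiv:1802.05247.
\bibitem[CT]{CT} D.-C. Cisinski, G. Tabuada, {\it Symmetric monoidal structure on non-commutative motives}, J. K-Theory 9 (2012).
\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, {\it On a theorem of Braden}, Transform. Groups 19 (2014).
\bibitem[FJR]{FJR} H. Fan, T. Jarvis, Y. Ruan, {\it The Witten equation, mirror symmetry, and quantum singularity theory}, Ann. of Math. 178 (2013).
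\bibitem[FK]{FK} D. Favero, B. Kim, {\it General GLSM invariants and their cohomological field theories}, arXiv:2006.12182.
\bibitem[HL]{HL} D. Halpern-Leistner, {\it The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).
\bibitem[KL]{KL} Y.-H. Kiem, J. Li, {\it Quantum singularity theory via cosection localization}, arXiv:1806.00116.
\bibitem[KM]{KM} M. Kontsevich, Yu. Manin, {\it Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994).
\bibitem[MS]{MS} E. Macr\`i, P. Stellari, {\it Infinitesimal derived Torelli theorem for K3 surfaces}, Int. Math. Res. Not. (2009).
\bibitem[MR]{MR} E. Mann, M. Robalo, {\it Brane actions, categorification of Gromov--Witten theory and quantum K-theory}, arXiv:1505.02964.
\bibitem[MOPPZ]{MOPPZ} A. Marian, D. Oprea, R. Pandharipande, A. Pixton, D. Zvonkine, {\it The Chern character of the Verlinde bundle over $\M_{g,n}$}, J. Reine Angew. Math. 732 (2017).
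\bibitem[Ol]{Ol} M. Olsson, {\it (Log) twisted curves}, Compos. Math. 143 (2007).
\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, {\it Relations on $\M_{g,n}$ via 3-spin structures}, J. Amer. Math. Soc. 28 (2015).
\bibitem[P]{P} A. Polishchuk, {\it Fundamental matrix factorization in the FJRW-theory revisited}, arXiv:1712.09414.
\bibitem[PV1]{PVst} A. Polishchuk, A. Vaintrob, {\it Matrix factorizations and singularity categories for stacks}, arXiv:1011.4544.
\bibitem[PV2]{PV} A. Polishchuk, A. Vaintrob, {\it Matrix factorizations and cohomological field theories}, arXiv:1105.2903.
\bibitem[Pr]{Pr} A. Preygel, {\it Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.
\bibitem[Th]{Th} R. Thomason, {\it Une formule de Lefschetz en K-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).
\bibitem[To]{To} B. To\"en, {\it Th\'eor\`emes de Riemann--Roch pour les champs de Deligne--Mumford}, K-Theory 18 (1999).
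\end{thebibliography}

\end{document}
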